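\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setenumerate{label=(\alph*), font=\normalfont}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\bbk}{\Bbbk}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\rdim}{\operatorname{rdim}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
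\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{Simple factors of finite subgroups of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the non-solvable part of a finite subgroup of the Cremona group
of rank $n$ in characteristic $0$.
Apart from alternating composition factors, the quotient by the solvable
radical has order at most $C^n$, where $C$ is an absolute constant.
If the radical is central, then the group has a faithful complex
representation of dimension at most $C^n$.
Both bounds are optimal up to the value of $C$, and both hold for all
rationally connected varieties.
The proof studies the entropy of heat flow on finite quotients of a Fano
variety.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Fix a field $\bbk$ of characteristic $0$, and write $\Cr_n(\bbk)$ for the
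\emph{Cremona group} of birational self-maps of $\bbP^n_\bbk$.
A list of its finite subgroups is not to be expected for large $n$.
One asks instead how quickly their complexity can grow with $n$.

Duncan, Heath and Urech \cite{DHU} measure this complexity by
representations. Let $\rdim_\bbk(G)$ be the least dimension of a faithful
representation of $G$ over $\bbk$, and let $c_n(\bbk)$ be its supremum over
the finite subgroups of $\Cr_n(\bbk)$.
They compute $c_1$ and $c_2$ and show that $c_n(\bbk) \ge 2^n$.
They also deduce that $c_n(\bbC)$ is finite from the work of Prokhorov and
Shramov \cite{PS} and Birkar \cite{Birkar}.
That argument goes through the boundedness of Fano varieties and gives no
rate of growth.

Explicit results in all dimensions have been obtained one prime at a time.
The ranks of abelian $p$-subgroups are bounded by work of Xu \cite{Xu} and
Koll\'ar and Zhuang \cite{KZ} (see also \cite{Haution}).
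Such bounds control the symmetric and alternating subgroups \cite{EJM}.
They say much less about groups of Lie type.
For a subgroup $\prod_i \PSL_2(p_i)$, they limit the number of factors but
not the primes $p_i$.

In this paper, we find the order of growth for all the other non-abelian
simple factors taken together.
Let $\cG_n$ be the class of finite groups that act faithfully on a complex
rationally connected variety of dimension $n$.
It contains all finite subgroups of $\Cr_n(\bbk)$.
Write $\Rad(G)$ for the largest solvable normal subgroup of $G$, and $a(G)$
for the product of the orders of the composition factors $A_m$, $m \ge 5$.
Composition factors are always counted with multiplicity.

\begin{thm} \label{thm:main}
There is an absolute constant $C$ such that every $G \in \cG_n$ satisfies
\[
[G : \Rad(G)] \le C^n \, a(G) \ .
\]
In particular, the orders of the composition factors that are neither
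cyclic nor alternating have product at most $C^n$.
The degrees of the alternating factors have sum at most $Cn$.
\end{thm}

Exponential growth does occur, since $\PSL_2(7)^{r}$ acts on
$(\bbP^2)^{r}$. The factor $a(G)$ is needed, since $A_{n+2}$ acts on
$\bbP^n$.
As an example, if $r$ is squarefree and $k \ge 5$, then
$\SL_k(\bbZ/r\bbZ)$ can lie in $\Cr_n(\bbC)$ only when
$n \ge c\,k^2 \log r$, where $c>0$ is absolute.
The same lower bound holds for its essential dimension, because a group of
essential dimension $n$ acts faithfully on a unirational $n$-fold.

We can now determine the growth of the representation dimension for
central extensions of groups with trivial radical, with no restriction on
their composition factors:

\begin{thm} \label{thm:rdim}
There is an absolute constant $C$ such that $\rdim_\bbC(G) \le C^n$ for
every $G \in \cG_n$ whose solvable radical is central.
For each $n \ge 2$, some such subgroup of $\Cr_n(\bbC)$ has
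$\rdim_\bbC(G) = 2^{n-1}$.
\end{thm}

We expect that $c_n(\bbC) \le C^n$, but we do not prove this.
For arbitrary $G \in \cG_n$, inducing from the radical gives
\[
\rdim_\bbC(G) \le C^n \, a(G) \, \rdim_\bbC(\Rad(G)) \ .
\]
What remains open concerns solvable groups and the way that large
alternating factors act on them.

Theorem~\ref{thm:main} is deduced from a result about spaces of
non-negative Ricci curvature. The terminology is recalled in
\S\ref{sec:prelim}.

\begin{thm} \label{thm:ricci}
There are absolute constants $w_1$ and $C$ with the following property.
Let $G$ be a direct product of groups $\PSL_{k_i}(q_i)$, each with $k_i$
even and of order at least $e^{w_1}$.
If $G$ acts almost freely on a compact $\mathrm{RCD}(0,N)$ space, then
$|G| \le C^N$.
\end{thm}

The generalized Margulis lemma of Kapovitch and Wilking \cite{KW} is the
qualitative model for this theorem. In place of their compactness
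arguments, we follow the information about $G$ that Brownian motion
retains at time $t$.
We show that the simple factors fall into blocks, each of which loses a
fixed proportion of its information while $t$ grows by a bounded factor.
Every such loss uses up a proportional part of the dimension $N$.

Several ideas come from elsewhere.
Lemma~\ref{lem:fisher} is a static version of the monotonicity of the
Fisher metric studied by Chow and Koirala \cite{CK}; compare \cite{ABBN}.
The commutator calculation in Proposition~\ref{prop:variance} follows
Ambrosio and Trevisan \cite{AT}.
The use of the Poincar\'e inequality in Corollary~\ref{cor:variance} is
due to Salez \cite{Salez}, and the distance in Lemma~\ref{lem:length} is
that of Gigli and Mantegazza \cite{GM}.
The proofs rely on the classification of finite simple groups, on theorems
of Evra, Kindler and Lifshitz \cite{EKL} and Green, Manners and Tao
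\cite{GMT}, and on a recent preprint of Guo, Song and Sturm \cite{GSS}.

We collect background in \S\ref{sec:prelim} and prove three general
estimates in \S\ref{sec:heat}.
A single group $\PSL_k(q)$ is treated in \S\ref{sec:psl}.
In \S\ref{sec:products}, we pass to products and prove
Theorem~\ref{thm:ricci}.
Theorem~\ref{thm:main} follows in \S\ref{sec:rc}, and
Theorem~\ref{thm:rdim} in \S\ref{sec:rdim}.

\section{Preliminaries}
\label{sec:prelim}

Constants implied by $O(\,\cdot\,)$ are absolute.
We write $\Ent$ for Shannon entropy, $\KL$ for relative entropy and $W_2$
for the quadratic Wasserstein distance.
The \emph{deficiency} of a probability measure $\mu$ on a finite group $H$
is $D(\mu) = \log|H| - \Ent(\mu)$.

\subsection*{Heat kernels}

Throughout, $M$ is a compact $\mathrm{RCD}(0,N)$ space whose measure $\mm$
has mass $1$. The basic example is a closed Riemannian $N$-manifold of
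non-negative Ricci curvature.
Let $P_t = e^{t\Delta}$ have kernel $p_t(x,y)$, and put
$\nu_{x,t} = p_t(x,\cdot)\,\mm$.
The kernel is positive and symmetric, and its eigenfunction expansion
converges in Lipschitz norm along with all time derivatives \cite{AHPT}.
This justifies the differentiations below.

We use the following standard inequalities; see \cite{BGL}, and
\cite{AGS,Savare,GL} for the non-smooth setting:
\begin{gather}
2t\,|\nabla P_t f|^2(x) \le \Var_{\nu_{x,t}}(f)
 \le 2t \int |\nabla f|^2 \, d\nu_{x,t}, \label{eq:poincare}\\
W_2(\rho,\nu_{x,t})^2 \le 4t \, \KL(\rho \,\|\, \nu_{x,t}),
 \label{eq:talagrand}\\
\KL(\nu_{x,t+s} \,\|\, \nu_{x',t+s})
 \le W_2(\nu_{x,t},\nu_{x',t})^2/(4s). \label{eq:harnack}
\end{gather}
Here \eqref{eq:talagrand} comes from the logarithmic Sobolev inequality
for $\nu_{x,t}$, which holds with constant $4t$.
Differentiating in $s$, the same inequality shows that
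$\|P_{\tau-s}f\|_{L^{r}(\nu_{x,s})}$ increases with $s$ when $(r-1)s$ is
held fixed. Take $s=\tau/9$, $r=4$ and $s=\tau$, $r=4/3$.
For $y \sim \nu_{x,T/8}$ followed by $z \sim \nu_{y,T}$, H\"older's
inequality then gives
\begin{equation} \label{eq:hyper}
\Prob(y \in Y,\ z \in Z) \le \Prob(y \in Y)^{3/4}\,\Prob(z \in Z)^{3/4}.
\end{equation}
Finally, for test functions $u,\alpha,\beta$, the Hessian of \cite{Gigli}
satisfies $\|\Hess u\|_2 \le \|\Delta u\|_2$ in Hilbert--Schmidt norm, and
\begin{equation} \label{eq:hess}
2\!\int\! \Hess u(\nabla\alpha,\nabla\beta)
= \!\int\! \Delta u \, \langle \nabla\alpha,\nabla\beta\rangle
- \Delta\alpha \, \langle \nabla u,\nabla\beta\rangle
- \Delta\beta \, \langle \nabla u,\nabla\alpha\rangle .
\end{equation}

\subsection*{The information function of an action}

A finite group $G$ acts \emph{almost freely} on $M$ if it acts by
measure-preserving isometries, freely outside a null set.
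All actions on $M$ are assumed to be of this kind.
For $H \subseteq G$, the quotient $M/H$ is again $\mathrm{RCD}(0,N)$
\cite{GKMS}, with heat kernel
\[
p^H_t(x,y) = \frac{1}{|H|}\sum_{h \in H} p_t(hx,y).
\]
Define
\[
\varphi_H(x,t) = \int \log\frac{p_t(x,y)}{p_t^H(x,y)} \, d\nu_{x,t}(y),
\qquad
\Phi_H(t) = \int \varphi_H(x,t)\, d\mm(x).
\]
The \emph{posterior} at time $t$ is the probability measure
\[
\mu_{x,y}(h) = \frac{p_t(hx,y)}{|H|\,p^H_t(x,y)}
\]
on $H$. Averaging over the orbit of $y$ shows that
$\varphi_H(x,t) = \int D(\mu_{x,y})\,d\nu_{x,t}(y)$.

The function $\Phi_H$ decreases from $\log|H|$ at $t=0$ to $0$ at
$t=\infty$.
For $H' \subseteq H$, the difference $\Phi_H - \Phi_{H'}$ is the relative
entropy of $p_t^{H'}$ with respect to $p_t^H$. It is therefore
non-negative and non-increasing, so
\begin{equation} \label{eq:subgroup}
\Phi_{H'}(t) - \Phi_{H'}(T) \le \Phi_H(t) - \Phi_H(T)
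\qquad (t \le T \le \infty).
\end{equation}
If $H'$ is normal in $H$, then $\Phi_H - \Phi_{H'}$ is the function
$\Phi_{H/H'}$ for the action on $M/H'$.
It is also the mean deficiency of the image of the posterior in $H/H'$.

\section{Heat Flow on Finite Quotients}
\label{sec:heat}

The dimension enters the proof only through the first lemma. Put
\[
F_H(t) = -t\,\frac{d}{dt} \iint p^H_t \log p^H_t \, d\mm \, d\mm,
\]
so that $-t\Phi_H'(t) = F_{\{1\}}(t) - F_H(t)$.

\begin{lem} \label{lem:fisher}
The function $F_H$ is non-increasing, with values in $[0,N/2]$.
\end{lem}

\begin{proof}
Replacing $M$ by $M/H$, we may assume $H$ is trivial.
By the heat equation and symmetry,
$F_H(t) = t\iint |\nabla_x p_t|^2/p_t$.
Choose a measurable orthonormal frame, which has at most $N$ members.
Fix a member $e$ and a point $x$ outside a null set.
Then $\langle \nabla_x p_t(x,\cdot), e\rangle$ solves the heat equation
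and has integral $0$.
Write it as $\xi_t\, p_t(x,\cdot)$. By \eqref{eq:poincare},
\[
\frac{d}{dt}\int \xi_t^2 \, d\nu_{x,t}
= -2\int |\nabla \xi_t|^2 \, d\nu_{x,t}
\le -\frac1t \int \xi_t^2 \, d\nu_{x,t}.
\]
Thus $t\int \xi_t^2\,d\nu_{x,t}$ is non-increasing.
Since $\int f\xi_t \, d\nu_{x,t} = \langle \nabla P_t f, e\rangle(x)$, the
first inequality in \eqref{eq:poincare} gives
\begin{equation} \label{eq:score}
\int \langle \nabla_x \log p_t(x,y), e\rangle^2 \, d\nu_{x,t}(y)
\le \frac{1}{2t}.
\end{equation}
Now sum over $e$ and integrate over $x$.
\end{proof}

The next estimate says that the posterior varies no more across all of $M$
than it does near a single point.
Fix $t$. Let $\Theta$ be a smooth function of a positive probability
measure on $G$, invariant under left and right translation and under
inversion. Define
\begin{align*}
\vartheta(x) &= \int \Theta(\mu_{x,y})\,d\nu_{x,t}(y),\\
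L(x,y) &= \Theta(\mu_{x,y})
 + \frac{d}{ds}\Big|_{s=0}\Theta\big((1-s)\mu_{x,y} + s\delta_1\big).
\end{align*}

\begin{prop} \label{prop:variance}
If $(x,y)$ has density $p_t$, then $\E(L \mid x) = \vartheta(x)$ and
\[
\Var_\mm(\vartheta) \le 25\, \E\big(L(x,y) - \vartheta(x)\big)^2 .
\]
\end{prop}

\begin{proof}
The function $f = p^G_t\,\Theta(\mu_{x,y})$ is homogeneous of degree $1$
in the variables $p_t(gx,y)$, with partial derivatives $L(gx,y)/|G|$.
Both $f$ and $L$ are symmetric in $x,y$ and invariant under the diagonal
action.
Euler's identity gives
$\vartheta(x) = \int f \, d\mm(y) = \E(L \mid x)$.

Put $\sigma^2 = \Var_\mm(\vartheta)$ and $v^2 = \E(L-\vartheta(x))^2$.
Let $\psi = P_t(\vartheta - \int\vartheta)$ and solve $\Delta u = \psi$.
These functions are $G$-invariant. Moreover,
$\|\Hess u\|_2 \le \sigma$, and $\sqrt{2t}\,\|\nabla\psi\|_2 \le \sigma$
by \eqref{eq:poincare}.
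Consider the derivation
$X = \langle\nabla u(x),\nabla_x\rangle + \langle\nabla u(y),\nabla_y\rangle$
on $M \times M$, and set $Z = X\log p_t + \psi(y)$.
Integration by parts and the chain rule give
\[
-2\int \psi\vartheta = \iint Xf = \iint L\,Xp_t
= \E(LZ) - \int\psi\vartheta .
\]
Hence $\int \psi\vartheta = -\E(LZ)$.

We claim that $\E(Z \mid x)=0$ and $\E(Z^2)^{1/2} \le (\pi+1)\sigma$.
For eigenfunctions $\alpha,\beta$, put $\alpha_s = P_s\alpha$,
$\beta_s = P_{t-s}\beta$ and
$b(s) = \int \alpha_s \langle\nabla u,\nabla\beta_s\rangle$.
Then $\E(\alpha(x)\beta(y)Z) = b(0)-b(t)$, while \eqref{eq:hess} yields
\[
-b'(s) = \int 2\Hess u(\nabla\alpha_s,\nabla\beta_s)
+ \alpha_s\langle\nabla\psi,\nabla\beta_s\rangle .
\]
Taking $\beta=1$ proves the first part of the claim.
In general, choose $z \sim \mm$ and then, independently,
$x \sim \nu_{z,s}$ and $y \sim \nu_{z,t-s}$.
Put $\xi = \nabla_z\log p_s(z,x)$ and $\zeta = \nabla_z\log p_{t-s}(z,y)$.
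The formula for $b'$ says that
\[
Z = \int_0^t \E\big(2\Hess u(\xi,\zeta) + \langle\nabla\psi,\zeta\rangle
\,\big|\, x,y\big)\,ds .
\]
Given $z$, the vectors $\xi$ and $\zeta$ are independent.
By \eqref{eq:score}, their second moment matrices are at most $1/(2s)$ and
$1/(2(t-s))$ times the identity. Therefore
\[
\E(Z^2)^{1/2} \le \int_0^t
\left(\frac{\|\Hess u\|_2}{\sqrt{s(t-s)}}
+ \frac{\|\nabla\psi\|_2}{\sqrt{2(t-s)}}\right) ds \le (\pi+1)\sigma ,
\]
as claimed.

It follows that $\int\psi\vartheta \le (\pi+1)\sigma v$.
Since $L$ is symmetric, we also have
\[
\sigma^2 - \int\psi\vartheta
= \tfrac12\,\E\big(\vartheta(x)-\vartheta(y)\big)^2 \le 2v^2 .
\]
Thus $\sigma^2 \le (\pi+1)\sigma v + 2v^2$, which forces $\sigma \le 5v$.
\end{proof}

\begin{cor} \label{cor:variance}
We have $\Var_\mm\big(\varphi_G(\cdot,t)\big) \le -50\,t\,\Phi_G'(t)$.
\end{cor}

\begin{proof}
Take $\Theta = D$, so that $L = \log(p_t/p_t^G)$.
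By \eqref{eq:poincare}, we have
$\E(L-\vartheta)^2 \le 2t\,\E|\nabla_y L|^2 = -2t\,\Phi_G'(t)$.
\end{proof}

Finally, we compare information with displacement. For fixed $t$, put
\[
|g|_x = t^{-1/2}\,W_2(\nu_{x,t},\nu_{gx,t}).
\]
Note that $|g^{-1}|_x = |g|_x$ and $|gh|_x \le |g|_x + |h|_x$.

\begin{lem} \label{lem:length}
Let $x \in M$.
\begin{enumerate}
\item If $y \sim \nu_{x,t}$ and then $g \sim \mu_{x,y}$, we have
$\E|g|_x^2 \le 16\,\varphi_G(x,t)$.
\item If $\kappa$ is a probability measure on a subgroup $H$ and $s>0$,
then
\[
\varphi_H(x,t+s) \le D(\kappa) + \frac{t}{4s}\,\E_{h\sim\kappa}|h|_x^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho_g$ be the law of $y$ given $g$.
Then $\E\KL(\rho_g\|\nu_{x,t})$ is the mutual information of $y$ and $g$,
which is at most $\E D(\mu_{x,y}) = \varphi_G(x,t)$.
The map $(y,g)\mapsto(g^{-1}y,g^{-1})$ preserves the joint law, so the
same bound holds for $\E\KL(\rho_g\|\nu_{gx,t})$.
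Now (a) follows from \eqref{eq:talagrand} and the triangle inequality.

For (b), Jensen's inequality gives
$\log p^H_{t+s}(x,y) \ge \E_\kappa \log p_{t+s}(hx,y) - D(\kappa)$.
Integrate against $\nu_{x,t+s}$ and apply \eqref{eq:harnack}.
\end{proof}

\section{Special Linear Groups}
\label{sec:psl}

In this section, we show that once $\PSL_k(q)$ has lost most of its
information, what is left decays quickly.

\begin{prop} \label{prop:psl}
There are absolute constants $\delta_0 \in (0,1)$, $K_0>1$ and $w_0$ with
the following property.
Let $S = \PSL_k(q)$ act on $M$, where $k$ is even and
$w = \log|S| \ge w_0$.
If $\Phi_S(t) \le \delta_0 w$, then $\Phi_S(K_0t) \le 10^{-4}\delta_0 w$.
\end{prop}

We need two results from additive combinatorics.
Below, $\SL_{k-j}(q)$ is embedded in $\SL_k(q)$ as a diagonal block.

\begin{thm}[{\cite[Theorem~1.2]{EKL}}] \label{thm:EKL}
There is an absolute constant $C_0$ such that, if $B \subseteq \SL_k(q)$
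has density $\alpha$, then $BB^{-1}BB^{-1}$ contains a conjugate of some
$\SL_{k-j}(q)$ of density at least $\alpha^{C_0}$.
\end{thm}

For probability measures $\mu,\mu'$ on a finite abelian group, put
$d(\mu,\mu') = \Ent(v-v') - \frac12\Ent(v) - \frac12\Ent(v')$, where
$v \sim \mu$ and $v' \sim \mu'$ are independent.
Let $U_A$ denote the uniform measure on $A$.

\begin{thm}[{\cite[Proposition~1.3]{GMT}}] \label{thm:GMT}
If $d(\mu,\mu')$ is less than a certain absolute constant, then some
subgroup $A$ satisfies
$d(\mu,U_A),\, d(\mu',U_A) \le 12\,d(\mu,\mu')$.
\end{thm}

We begin with a much weaker decay estimate.

\begin{lem} \label{lem:plateau}
Let $V$ be an abelian minimal normal subgroup of a group acting on $M$,
and put $\lambda = \Phi_V(t)-\Phi_V(2t)$. Then
\[
\min\big(\Phi_V(t),\ \log|V| - \Phi_V(t)\big) \le 1 + O(\lambda\log|V|).
\]
\end{lem}

\begin{proof}
We may assume that $\lambda$ is small.
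Choose $x \sim \mm$ and independent $y,y' \sim \nu_{x,t}$, so that
$(y,y')$ has density $p_{2t}$.
Using a fundamental domain, describe each point by its orbit and an
element of $V$.
Given the three orbits, the positions of $y$ and $y'$ relative to $x$ are
independent. Up to translations and a common sign, their laws are
$\mu_{x,y}$ and $\mu_{x,y'}$.
Forgetting the orbit of $x$ can only increase the conditional entropy of
their difference, and it then equals $\log|V|-\Phi_V(2t)$.
Hence $\E\, d(\mu_{x,y},\mu_{x,y'}) \le \lambda$.

Say that $\mu$ has \emph{type} $A$ if it is within $1/20$ in total
variation of the uniform measure on a coset of the subgroup $A$, and
$|\Ent(\mu)-\log|A|| \le 1$.
Cosets of distinct subgroups are at distance at least $1/2$, so the type
is unique if it exists. We have
\[
2d(\mu,U_A) = \KL(\mu\,\|\,\mu*U_A) + \Ent(\mu \bmod A),
\]
and the difference of the two terms on the right is $\log|A|-\Ent(\mu)$.
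So $\mu$ has type $A$ whenever $d(\mu,U_A)$ is small.
By Theorem~\ref{thm:GMT} and Markov's inequality, $\mu_{x,y}$ and
$\mu_{x,y'}$ have a common type with probability $1-O(\lambda)$.

Let $\mathcal{S}$ be any set of subgroups.
Choose a $10$-Lipschitz function $\Theta$ with values in $[0,1]$ that
equals $1$ within $1/5$ of the cosets of members of $\mathcal{S}$, and $0$
within $1/5$ of all other cosets.
Mollify it slightly and symmetrize, so that
Proposition~\ref{prop:variance} applies.
Then $L$ is bounded by $11$. If $\mu_{x,y}$ has a type, then $L$ is the
indicator that this type lies in $\mathcal{S}$. Thus
\[
\E(L-\vartheta)^2 = \tfrac12\,\E\big(L(x,y)-L(x,y')\big)^2 = O(\lambda),
\]
and the proposition gives $\Var(L) = O(\lambda)$.

So the sets $\mathcal{S}$ and $\mathcal{S}^c$ of types have probabilities
with product $O(\lambda)$.
As $\mathcal{S}$ is arbitrary, a single type $A$ has probability
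$1-O(\lambda)$.
The law of the type is invariant under conjugation, so $A = 0$ or $A=V$.
The lemma follows since $\Phi_V(t) = \log|V| - \E\,\Ent(\mu_{x,y})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:psl}]
Write $\delta = \delta_0$.
We take $\delta$ small, then $K_1$ and $K_2$ large in terms of $\delta$,
and finally $w_0$ large.
It suffices to show that $\Phi_S(K_1K_2t) = O(\delta^2 w)$.
Note that $q^{k^2-2} \le |S| \le q^{k^2}$.
In particular, $b := \frac18 k\log q$ is large.

\smallskip\noindent
\textbf{Step 1: attaching subspaces to points.}
Choose $t_1 \in [t,K_1t]$ with $-t_1\Phi_S'(t_1) \le \delta w/\log K_1$.
Call $x$ \emph{good} if $\varphi_S(x,t_1) \le 2\delta w$.
By Corollary~\ref{cor:variance}, the measure $\beta$ of the bad points
satisfies
\begin{equation} \label{eq:bad}
\beta \le \frac{50}{\delta w \log K_1}.
\end{equation}

Let $x$ be good. Using lengths at time $t_1$, put
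$B = \{g : |g|_x^2 \le 64\delta w\}$.
The measure $\kappa = \int\mu_{x,y}\,d\nu_{x,t_1}(y)$ has
$\kappa(B)\ge 1/2$ by Lemma~\ref{lem:length}(a). Hence
\[
\tfrac12\log(|S|/|B|) - \log 2 \le D(\kappa) \le 2\delta w,
\]
and $B$ has density at least $e^{-5\delta w}$.
The index of $\SL_{k-i}(q)$ is at least $q^{ik}/4$ for $i<k$.
Put $j = \lfloor 6C_0\delta k\rfloor \le k/32$.
By Theorem~\ref{thm:EKL}, there is a conjugate $H(x)$ of $\SL_{k-j}(q)$
all of whose elements satisfy $|h|_x^2 \le 2^{10}\delta w$.
Lemma~\ref{lem:length}(b) gives
\begin{equation} \label{eq:defect}
\varphi_{H(x)}(x,T) \le w\,t_1/T \qquad (T \ge 2t_1).
\end{equation}

The group $H(x)$ fixes pointwise a $j$-dimensional subspace
$E(x) \subseteq \bbF_q^k$ and is the special linear group of a complement
$E'(x)$.
It also fixes pointwise the annihilator $E^*(x)$ of $E'(x)$ in the dual
space.
For bad $x$, let $H(x)$, $E(x)$ and $E^*(x)$ be trivial.
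Making the choices measurably on a fundamental domain, we may assume that
they are equivariant. For $(x,z)$ with density $p_T$, define
\[
I(T) = \E\dim\big(E(x)\cap E(z)\big), \qquad
I^*(T) = \E\dim\big(E^*(x)\cap E^*(z)\big).
\]
Put $T_0 = K_2t_1$. In the next two steps, we prove that
\begin{equation} \label{eq:I}
I(T_0) = O(\delta^2k).
\end{equation}
We may assume $j \ge 1$ for this purpose.
The same argument applies to $I^*$.

\smallskip\noindent
\textbf{Step 2: intersections persist.}
We claim that, for $T \ge T_0$,
\begin{equation} \label{eq:persist}
I(T) - I(9T/8) \le j\beta + O(q^{-k/4}) + O(kt_1/T).
\end{equation}
Choose $x\sim\mm$, then $y\sim\nu_{x,T/8}$, then $z\sim\nu_{y,T}$.
Bad $x$ contribute at most $j\beta$ to the left side, so we fix a good
$x$.
Let a bar denote projection to $E'(x)$ along $E(x)$, and put
$r = \dim(\overline{E(y)}\cap\overline{E(z)})$. Then
\[
\dim\big(E(y)\cap E(z)\big) \le \dim\big(E(x)\cap E(z)\big) + r .
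\]

Put $\Lambda_1 = \log(p_{T/8}/p_{T/8}^{H(x)})(x,y)$ and
$\Lambda_2 = \log(p_{9T/8}/p_{9T/8}^{H(x)})(x,z)$.
For $1 \le m \le j$, the group $H(x)$ acts transitively on the linearly
independent $m$-tuples $u$ in $E'(x)$.
Their number lies between $q^{m(k-j)}/4$ and $q^{m(k-j)}$, and at most
$q^{mj}$ of them lie in $\overline{E(y)}$.
Since the density $p_{T/8}^{H(x)}(x,\cdot)$ is $H(x)$-invariant, each $u$
satisfies
\[
\Prob\big(u \subseteq \overline{E(y)},\ \Lambda_1 \le mb\big)
\le 4e^{mb}q^{m(2j-k)} .
\]
The same bound holds for $z$ and $\Lambda_2$.
By \eqref{eq:hyper} and a union bound over $u$,
\[
\Prob(r \ge m,\ \Lambda_1 \le mb,\ \Lambda_2 \le mb)
\le 8\,q^{m(k-j)}\big(e^{mb}q^{m(2j-k)}\big)^{3/2} \le 8\,q^{-mk/4}.
\]
Next, $\E e^{-\Lambda_i} = 1$, so
$\E\Lambda_i = \E(\Lambda_i - 1 + e^{-\Lambda_i})
\ge \frac12\E(\Lambda_i 1_{\Lambda_i>2})$.
Together with \eqref{eq:defect}, this gives
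\[
\sum_{m\ge1}\Prob(\Lambda_i > mb) \le 2\,\E\Lambda_i/b = O(kt_1/T).
\]
Summing over $m$ bounds $\E r$ and proves \eqref{eq:persist}.

\smallskip\noindent
\textbf{Step 3: intersections eventually disappear.}
Fix a subspace $F \subseteq \bbF_q^k$ of dimension $k/2$.
Let $V$ be the group of order $q^{k^2/4}$ that acts trivially on $F$ and
on $\bbF_q^k/F$.
It is a minimal normal subgroup of the stabilizer of $F$ in $S$, and
$\Phi_V(T_0) \le \delta w$.
By Lemma~\ref{lem:plateau}, as long as $\Phi_V \ge \delta^2w$, doubling
the time multiplies $\Phi_V$ by at most $1-c/w$, where $c>0$ is absolute.
Hence $\Phi_V(T_1) \le \delta^2w$ at a time $T_1 = (9/8)^sT_0$, where
$s = O(w\log(1/\delta))$ is an integer.

By equivariance, $E(z)\cap F \ne 0$ with probability at most $q^{j-k/2}$.
Suppose $E(z)\cap F = 0$. A uniform element $v \in V$ then sends an
independent $m$-tuple in $E(z)$ to each of $q^{mk/2}$ tuples with equal
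probability. Therefore, for any $x$,
\[
\Prob_v\big(\dim(E(x)\cap E(vz)) \ge m\big)
\le q^{2mj-mk/2} \le e^{-2mb}.
\]
Let $f(x,z) = b\dim(E(x)\cap E(z))$ if $E(z)\cap F=0$, and $f=0$
otherwise.
We have shown that $\iint e^f p^V_{T_1} \le 2$.
The variational formula for relative entropy gives
$\iint f\,p_{T_1} \le \Phi_V(T_1)+\log 2$, so $I(T_1) = O(\delta^2k)$.
Summing \eqref{eq:persist}, we obtain
\[
I(T_0) \le O(\delta^2k) + sj\beta + O(sq^{-k/4}) + O(k/K_2).
\]
The term $sj\beta$ is at most $\delta^2k$ by \eqref{eq:bad} and the choice
of $K_1$. The last two terms are at most $\delta^2 k$ by the choices of
$w_0$ and $K_2$. This proves \eqref{eq:I}.

\smallskip\noindent
\textbf{Step 4: conclusion.}
We have $H(hx)=H(x)$ for $h \in H(x)$. Thus averaging over the sets
$H(x)x$ is a conditional expectation $Q$ on $M$.
Write $p = p_{T_0}$ and $\tilde p = (Q\otimes Q)p$.
By the chain rule, monotonicity of relative entropy and \eqref{eq:defect},
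\[
\KL(p\,\|\,\tilde p)
\le \KL(p\,\|\,(Q\otimes1)p) + \KL(p\,\|\,(1\otimes Q)p) \le 2w/K_2 .
\]
The value $\tilde p(x,z)$ is the average of $p(gx,z)$ over
$g \in H(z)H(x)$. Hence
\[
\frac{\tilde p(x,z)}{p^S(x,z)}
\le \frac{|\SL_k(q)|\,|H(x)\cap H(z)|}{|H(x)|\,|H(z)|}.
\]
Suppose $x$ and $z$ are good. If $j=0$, the right side is $1$.
Otherwise, let $m$ and $m^*$ be the dimensions of $E(x)\cap E(z)$ and
$E^*(x)\cap E^*(z)$.
For $g \in H(x)\cap H(z)$, the map $g-1$ kills $E(x)+E(z)$ and has image
in $E'(x)\cap E'(z)$.
There are at most $q^{(k-2j+m)(k-2j+m^*)}$ such maps.
Since $|H(x)| \ge q^{(k-j)^2-2}$, the right side is at most
$q^{6j^2+(m+m^*)k}$.

For all $x$ and $z$, we have $\tilde p/p^S \le e^w$. Altogether,
\[
\Phi_S(T_0) \le \frac{2w}{K_2} + 2\beta w
+ \big(6j^2 + kI(T_0) + kI^*(T_0)\big)\log q = O(\delta^2w).
\]
Since $T_0 \le K_1K_2t$, the proof is complete.
\end{proof}

\section{Products of Simple Groups}
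\label{sec:products}

Let $G = \prod_{i\in J}S_i$ be as in Theorem~\ref{thm:ricci}, where
$w_1 \ge w_0$ is large.
For $B \subseteq J$, put $G_B = \prod_{i\in B}S_i$ and $w(B) = \log|G_B|$.
We now write $w = w(J)$ and $\delta = \delta_0/32$.

Information about $G$ may lie in correlations between the factors, and
Proposition~\ref{prop:psl} does not remove these.
We use commutators to do so.

\begin{lem} \label{lem:block}
There are absolute constants $K>1$ and $\varepsilon>0$ with the following
property.
If $\Phi_G(t) = \delta w$ and $\Phi_{G_B}(t) \ge \delta w(B)$ for all
$B \subseteq J$, then
\[
\Phi_G(t) - \Phi_G(Kt) \ge \varepsilon w .
\]
\end{lem}

\begin{proof}
Let $\Psi_s(A) = \Phi_G(s) - \Phi_{G_{J\setminus A}}(s)$ be the mean
deficiency of the image in $G_A$ of the posterior at time $s$.
For disjoint $A$ and $B$, put $\Psi_s(B|A) = \Psi_s(A\cup B)-\Psi_s(A)$.
This is $w(B)$ minus a conditional entropy, so it increases with $A$.
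Consequently,
\begin{equation} \label{eq:super}
\Psi_s(B|A) \ge \sum_{i\in B}\Psi_s(i|A).
\end{equation}
Also, $\Psi_s(i|A)$ is the function $\Phi_{S_i}(s)$ on the quotient of $M$
by the factors outside $A\cup\{i\}$.
Put $T = K_0t$. By Proposition~\ref{prop:psl},
\begin{equation} \label{eq:decay}
\Psi_t(i|A) \le \delta_0 w(i) \quad\Longrightarrow\quad
\Psi_T(i|A) \le 10^{-4}\delta_0 w(i).
\end{equation}

Let $A_\theta$ contain each index independently with probability $\theta$,
and put $\psi_s(\theta) = \E\Psi_s(A_\theta)$.
The derivative
$\psi_s'(\theta) = \sum_i\E\Psi_s(i\,|\,A_\theta\setminus\{i\})$
is non-negative and non-decreasing.
For $s \ge t$, we have $\psi_s(1)\le\delta w$, so
$\psi_s'(3/4) \le 4\delta w$.
Put $\eta = 1/4000$. By the pigeonhole principle, some
$\theta\in[1/2,\,3/4-\eta]$ satisfies
\[
\psi_T'(\theta+\eta)-\psi_T'(\theta) \le 16\eta\delta w .
\]

Choose random sets $B,A_1,A_2$ with $A_1\cup A_2 = J\setminus B$ by
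treating the indices independently.
Each index lies in $B$ with probability $\eta$, and in $A_l$ with
probability $\theta$ for $l=1,2$. This is possible since $\theta\ge1/2$.
Let $R$ be the set of $i\in B$ such that $\Psi_t(i|A_l) > \delta_0w(i)$
for some $l$, and put $B' = B\setminus R$. Then
\[
\E\,w(R) \le 2\eta\,\psi_t'(\theta)/\delta_0 \le \eta w/4,
\qquad\text{so}\qquad \E\,w(B') \ge 3\eta w/4 .
\]
Put $D_l = \Psi_T(B'\,|\,A_l\cup R) = \Psi_T(B|A_l)-\Psi_T(R|A_l)$.
By \eqref{eq:super} and \eqref{eq:decay},
\[
D_l \le \Psi_T(B|A_l) - \sum_{i\in B}\Psi_T(i|A_l)
+ 10^{-4}\delta_0 w(B).
\]
Taking expectations, we find that
\begin{equation} \label{eq:Dl}
\E D_l \le \psi_T(\theta+\eta)-\psi_T(\theta)-\eta\psi_T'(\theta)
+ 10^{-4}\delta_0\eta w \le \eta\delta w/100 .
\end{equation}

Now fix these sets and a point $x$, and work at time $T$.
Choose $y\sim\nu_{x,T}$ and $g\sim\mu_{x,y}$.
Then choose $g'$ from $\mu_{x,y}$, conditioned to agree with $g$ on
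$A_l\cup R$.
The element $h_l = g^{-1}g'$ is trivial on $A_l\cup R$.
Conditioning on $y$ and $g$ shows that the deficiency of its component in
$G_{B'}$, averaged over $x$, is at most $D_l$.

Take independent $h_1,h_1',h_2,h_2'$, where $h_l'$ is a copy of $h_l$, and
put
\[
h = [h_1,h_2]\,[h_1',h_2'].
\]
Then $h \in G_{B'}$, and $h$ depends only on the components in $G_{B'}$.
It is a product of $16$ posterior samples and their inverses, so
$\E|h|_x^2 \le 2^{12}\varphi_G(x,T)$ by Lemma~\ref{lem:length}(a).

By the Frobenius formula, a product of two commutators of uniform elements
of $S_i$ has density at most $\sum_\chi\chi(1)^{-2}$, where $\chi$ runs
over the irreducible characters.
This sum tends to $1$ as $|S_i|\to\infty$ \cite{LS}, so we may assume it
is at most $2$.
Relative entropy does not increase under maps. Hence the deficiency of $h$
in $G_{B'}$, averaged over $x$, is at most $2D_1+2D_2+|B'|$.
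For any $K'>0$, Lemma~\ref{lem:length}(b) gives
\[
\Phi_{G_{B'}}\big((1+K')T\big)
\le 2D_1+2D_2+\frac{w(B')}{w_1}+\frac{2^{10}\delta w}{K'} .
\]

If $w_1$ and $K'$ are large, then by \eqref{eq:Dl} the right side has
expectation at most $\eta\delta w/4$.
On the other hand, $\E\,\Phi_{G_{B'}}(t) \ge 3\eta\delta w/4$ by
hypothesis.
By \eqref{eq:subgroup}, the lemma holds with $K = (1+K')K_0$ and
$\varepsilon = \eta\delta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
Let $t_1$ be the first time at which some non-empty $B_1 \subseteq J$
satisfies $\Phi_{G_{B_1}}(t_1) = \delta w(B_1)$.
Then Lemma~\ref{lem:block} applies to $G_{B_1}$ at time $t_1$.
Every $B$ disjoint from $B_1$ satisfies
\[
\Phi_{G_{B\cup B_1}}(t_1)-\Phi_{G_{B_1}}(t_1) \ge \delta w(B).
\]
So we may repeat the construction on $M/G_{B_1}$, starting from time
$t_1$.
We obtain a partition $J = B_1\sqcup\dots\sqcup B_r$ and times
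$t_1\le\dots\le t_r$.

Put $H_i = G_{B_1\cup\dots\cup B_i}$ and $H_0=\{1\}$.
Lemma~\ref{lem:block}, applied to $G_{B_i}$ acting on $M/H_{i-1}$, says
that
\[
\varepsilon\,w(B_i)
\le \int_1^K \big(F_{H_{i-1}}(st_i)-F_{H_i}(st_i)\big)\,\frac{ds}{s}.
\]
By Lemma~\ref{lem:fisher}, we have $F_{H_i}(st_{i+1}) \le F_{H_i}(st_i)$.
Thus the integrands have sum at most $F_{H_0}(st_1) \le N/2$.
We conclude that $\log|G| \le N\log K/(2\varepsilon)$.
\end{proof}

\section{Rationally Connected Varieties}
\label{sec:rc}

A finite subgroup of $\Cr_n(\bbk)$ is defined over a subfield that embeds
in $\bbC$, and it acts regularly on a smooth projective model.
It therefore lies in $\cG_n$.
Finite quotients of rationally connected varieties are rationally
connected, so $\cG_n$ is closed under subquotients.
By \cite[Corollary~9]{KZ},
\begin{equation} \label{eq:rank}
\text{every abelian group in $\cG_n$ is generated by $2n$ elements.}
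\end{equation}

The link with Ricci curvature is provided by the following theorem.

\begin{thm}[{\cite[Theorem~1.1]{GSS}}] \label{thm:GSS}
Let $X$ be a compact normal K\"ahler space of dimension $n \ge 2$ with klt
singularities, with a smooth K\"ahler form $\omega_0$ and a smooth adapted
measure $\Omega$.
Let $\omega\in[\omega_0]$ be a closed positive current with bounded
potentials such that $\omega^n/\Omega \in L^p(\Omega)$ for some $p>1$.
Suppose that $\omega$ is a smooth K\"ahler metric with
$\operatorname{Ric}\omega\ge-\omega$ on $X_{\mathrm{reg}}$.
Then the completion of $(X_{\mathrm{reg}},\omega,\omega^n)$ is a compact
$\mathrm{RCD}(-1,2n)$ space.
\end{thm}

\begin{lem} \label{lem:fano}
If a finite group $G$ acts faithfully on a klt Fano variety $X$ of
dimension $n$, then it acts almost freely on a compact
$\mathrm{RCD}(0,2n)$ space.
\end{lem}

\begin{proof}
For $n=1$, use the round sphere.
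Otherwise, a pluri-anticanonical embedding gives a $G$-invariant Hermitian
metric on $-K_X$ whose curvature $\omega_0$ is a K\"ahler form.
Let $\Omega$ be the associated adapted measure, scaled to have the same
mass as $\omega_0^n$.
By \cite{EGZ}, there is a unique $\omega\in[\omega_0]$ with bounded
potentials and $\omega^n = \Omega$, and it is a smooth K\"ahler metric on
$X_{\mathrm{reg}}$.
It is $G$-invariant by uniqueness, and
$\operatorname{Ric}\omega = \omega_0 \ge 0$.

Apply Theorem~\ref{thm:GSS} to $s\omega$ for every $s>0$.
The completion for $\omega$ is then $\mathrm{RCD}(-s,2n)$ for all $s$, and
hence $\mathrm{RCD}(0,2n)$.
Fixed loci of non-trivial elements are proper subvarieties, so they are
null sets.
\end{proof}

Define the \emph{weight} of a non-abelian simple group $S$ to be $m$ if
$S \cong A_m$, and $\log|S|$ otherwise.
Let $\wt(G)$ be the sum of the weights of the non-abelian composition
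factors of $G$.

\begin{prop} \label{prop:weight}
If $G\in\cG_n$ is a direct product of $r$ non-abelian simple groups, then
$r \le n$ and $\wt(G) = O(n)$.
\end{prop}

\begin{proof}
First suppose that the factors are as in Theorem~\ref{thm:ricci}.
We show by induction on $n$ that $|G| \le C^{2n}$, with $C$ as in that
theorem.
As in \cite{PS}, the equivariant minimal model program \cite{BCHM} gives a
$G$-Mori fiber space $X\to Y$, where $Y$ is rationally connected.
The kernel of the action on $Y$ is a product of some of the factors.
It acts faithfully on a general fiber, which is a terminal Fano variety of
some dimension $f \ge 1$.
So it has order at most $C^{2f}$, by Lemma~\ref{lem:fano} and
Theorem~\ref{thm:ricci}.
The product of the other factors acts faithfully on $Y$, and the induction
applies.

Now consider the general case.
Every non-abelian simple group contains $(\bbZ/2\bbZ)^2$.
The group $A_m$ contains an elementary abelian $2$-group of rank at least
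$m/4$.
The Suzuki group over $\bbF_{2^e}$ has order less than $2^{5e}$ and
contains $(\bbZ/2\bbZ)^e$.
By \eqref{eq:rank}, we have $r\le n$, and the alternating and Suzuki
factors have total weight $O(n)$.
The same is true of the factors of bounded order.

Each remaining factor $S$ is of Lie type, and has a subquotient
$\PSL_k(q)$ with $k$ even and $\log|S| = O(\log|\PSL_k(q)|)$.
For classical groups of large rank, use the stabilizer of a totally
singular subspace of the largest even dimension.
In bounded rank, use a subgroup $\SL_2(q)$ or $\PSL_2(q)$ over the field
of definition.
Since $S$ is large, this subquotient has order at least $e^{w_1}$.
The product of these subquotients lies in $\cG_n$, so the first case
applies to it.
\end{proof}

Let $s(G)$ be the largest order of a solvable subgroup of $G$.
By a theorem of Dixon \cite{Dixon}, a permutation group of degree $m$ has
$s(G) \le 24^{m/3}$.

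\begin{lem} \label{lem:frattini}
If $H$ is normal in $G$ and $P$ is a Sylow subgroup of $H$, then
$s(G) \ge s(G/H)\,|P|$.
\end{lem}

\begin{proof}
Let $U/H$ be solvable of order $s(G/H)$.
By the Frattini argument, the normalizer of $P$ in $U$ maps onto $U/H$.
Let $U'$ be a minimal subgroup of this normalizer that does so.
Then $U'\cap H$ lies in the Frattini subgroup of $U'$, so $U'$ is
solvable.
The solvable group $U'P$ has order at least $|U/H|\,|P|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $G_0=G$.
Given $G_i$, the socle of $G_i/\Rad(G_i)$ is a product of $r_i$
non-abelian simple groups and has trivial centralizer.
Let $G_{i+1}$ be the permutation group induced on these factors.
Outer automorphism groups of simple groups are solvable, so $\wt(G)$ is
the sum of the weights of all these socles.

We have $r_0\le n$. Since $4^{r_{i+1}}$ divides $r_i!$, we also have
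$r_{i+1}\le r_i/2$.
Moreover, $G_{i+1}\in\cG_{r_i}$ by permuting coordinates.
Proposition~\ref{prop:weight} now gives
\begin{equation} \label{eq:wt}
\wt(G) = O(n+r_0+r_1+\cdots) = O(n).
\end{equation}

It remains to bound the cyclic composition factors of $G/\Rad(G)$.
Some come from outer automorphisms of the simple factors $S$ of its socle.
Their orders have product at most $e^{\wt(G)}$, because
$|\operatorname{Out}(S)| \le e^{\wt(S)}$.
The others are composition factors of $G_1$.
By Lemma~\ref{lem:frattini}, their orders have product at most
$s(G_1)\le 24^{n/3}$.
\end{proof}

\section{Representation Dimension}
\label{sec:rdim}

To prove Theorem~\ref{thm:rdim}, we must remove the factor $a(G)$.
This is a matter of Clifford theory.

\begin{lem} \label{lem:clifford}
There is an absolute constant $c$ with the following property.
If $Z$ is a central subgroup of a finite group $G$ and $\lambda$ is a
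linear character of $Z$, then some irreducible character of $G$ lying over
$\lambda$ has degree at most $s(G/Z)^c$.
\end{lem}

\begin{proof}
We use induction on $|G/Z|$.
Let $H/Z$ be a minimal normal subgroup of $G/Z$.
We claim that there are an irreducible character $\theta$ of $H$ over
$\lambda$, with stabilizer $T$ in $G$, and a Sylow subgroup $P$ of $H/Z$
such that
\[
[G:T]\,\theta(1) \le |P|^c .
\]
The left side is always at most $|H/Z|$.
This suffices unless $H/Z\cong A_m^r$ with $m\ge8$, since the order of any
other simple group is bounded by a fixed power of the order of one of its
Sylow subgroups.

In the remaining case, $H$ is the product of $Z$ and a quotient of
$\widetilde{A}_m^{\,r}$, where $\widetilde{A}_m$ is the double cover.
Take $\theta$ to be a tensor product of trivial and basic spin characters,
as dictated by $\lambda$.
There are at most two basic spin characters, and their degree is at most
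$2^{m/2}$.
Thus $[G:T]\,\theta(1) \le 2^{r}2^{mr/2} \le |P|^4$ for a Sylow
$2$-subgroup $P$. This proves the claim.

The character triple $(T,H,\theta)$ is isomorphic to one whose normal
subgroup is central \cite[Theorem~11.28]{Isaacs}.
By induction, $T$ has an irreducible character over $\theta$ of degree at
most $\theta(1)\,s(T/H)^c$.
The induced character of $G$ is irreducible. Its degree is at most
$s(G/Z)^c$ by the claim and Lemma~\ref{lem:frattini}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rdim}]
Put $Z=\Rad(G)$.
The number $s(G/Z)$ is at most the product of the values of $s$ on the
composition factors of $G/Z$.
By Theorem~\ref{thm:main} and Dixon's bound, $s(G/Z) \le e^{O(n)}$.
By \eqref{eq:rank}, there are $2n$ linear characters of $Z$ with trivial
common kernel.
Lemma~\ref{lem:clifford} thus gives a representation of $G$ of dimension
$e^{O(n)}$ that is faithful on $Z$.

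Consider the simple factors of the socle of $G/Z$.
Take the $3$-cycles of each factor $A_m$ with $m\ge8$, and all elements of
the other factors.
The group $G/Z$ acts faithfully on this set by conjugation, and the set
has size $e^{O(n)}$ by \eqref{eq:wt}.
Adding this permutation representation proves the upper bound.

For the lower bound, let the binary icosahedral group $\SL_2(5)$ act on
$\bbC^2$.
Let $G$ be the image of $\SL_2(5)^{n-1}$ acting on
$(\bbC^2)^{\otimes(n-1)}$.
It acts faithfully on the cone of decomposable tensors, which is a
rational variety of dimension $n$.
Its radical is the central subgroup $\{\pm1\}$.
An irreducible representation on which $-1$ acts non-trivially is a tensor
product of $n-1$ faithful representations of $\SL_2(5)$.
Hence $\rdim_\bbC(G) = 2^{n-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS}
L.~Ambrosio, N.~Gigli and G.~Savar\'e,
\emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci
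curvature bounds}, Ann. Probab. \textbf{43} (2015).

\bibitem{AHPT}
L.~Ambrosio, S.~Honda, J.~Portegies and D.~Tewodrose,
\emph{Embedding of $\mathrm{RCD}^*(K,N)$ spaces in $L^2$ via
eigenfunctions}, J. Funct. Anal. \textbf{280} (2021).

\bibitem{AT}
L.~Ambrosio and D.~Trevisan,
\emph{Well-posedness of Lagrangian flows and continuity equations in
metric measure spaces}, Anal. PDE \textbf{7} (2014).

\bibitem{ABBN}
S.~Artstein, K.~Ball, F.~Barthe and A.~Naor,
\emph{Solution of Shannon's problem on the monotonicity of entropy},
J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem{BGL}
D.~Bakry, I.~Gentil and M.~Ledoux,
\emph{Analysis and geometry of Markov diffusion operators},
Springer, 2014.

\bibitem{Birkar}
C.~Birkar,
\emph{Singularities of linear systems and boundedness of Fano varieties},
Ann. of Math. \textbf{193} (2021).

\bibitem{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
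\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{CK}
B.~Chow and R.~Koirala,
\emph{The Fisher metric of the Ricci flow heat kernel},
arXiv:2608.14478.

\bibitem{Dixon}
J.~D.~Dixon,
\emph{The Fitting subgroup of a linear solvable group},
J. Austral. Math. Soc. \textbf{7} (1967).

\bibitem{DHU}
A.~Duncan, B.~Heath and C.~Urech,
\emph{Representations of finite subgroups of Cremona groups},
arXiv:2507.04474.

\bibitem{EJM}
L.~Esser, L.~Ji and J.~Moraga,
\emph{Symmetries of Fano varieties}, J. Reine Angew. Math. (2025).

\bibitem{EKL}
S.~Evra, G.~Kindler and N.~Lifshitz,
\emph{Polynomial Bogolyubov for special linear groups via tensor rank},
arXiv:2404.00641.

\bibitem{EGZ}
P.~Eyssidieux, V.~Guedj and A.~Zeriahi,
\emph{Singular K\"ahler--Einstein metrics},
J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{GKMS}
F.~Galaz-Garc\'ia, M.~Kell, A.~Mondino and G.~Sosa,
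\emph{On quotients of spaces with Ricci curvature bounded below},
J. Funct. Anal. \textbf{275} (2018).

\bibitem{Gigli}
N.~Gigli,
\emph{Nonsmooth differential geometry},
Mem. Amer. Math. Soc. \textbf{251} (2018).

\bibitem{GL}
N.~Gigli and M.~Ledoux,
\emph{From log Sobolev to Talagrand: a quick proof},
Discrete Contin. Dyn. Syst. \textbf{33} (2013).

\bibitem{GM}
N.~Gigli and C.~Mantegazza,
\emph{A flow tangent to the Ricci flow via heat kernels and mass
transport}, Adv. Math. \textbf{250} (2014).

\bibitem{GMT}
B.~Green, F.~Manners and T.~Tao,
\emph{Sumsets and entropy revisited}, arXiv:2306.13403.

\bibitem{GSS}
B.~Guo, J.~Song and J.~Sturm,
\emph{Ricci entropy, RCD structures and K\"ahler spaces},
arXiv:2609.28986.

\bibitem{Haution}
O.~Haution,
\emph{Essential $p$-dimension and Chern numbers}, arXiv:2608.08877.

\bibitem{Isaacs}
I.~M.~Isaacs,
\emph{Character theory of finite groups}, Academic Press, 1976.

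\bibitem{KW}
V.~Kapovitch and B.~Wilking,
\emph{Structure of fundamental groups of manifolds with Ricci curvature
bounded below}, arXiv:1105.5955.

\bibitem{KZ}
J.~Koll\'ar and Z.~Zhuang,
\emph{Essential dimension of isogenies}, arXiv:2402.15362.

\bibitem{LS}
M.~W.~Liebeck and A.~Shalev,
\emph{Fuchsian groups, finite simple groups and representation varieties},
Invent. Math. \textbf{159} (2005).

\bibitem{PS}
Yu.~Prokhorov and C.~Shramov,
\emph{Jordan property for Cremona groups},
Amer. J. Math. \textbf{138} (2016).

\bibitem{Salez}
J.~Salez,
\emph{Cutoff for non-negatively curved diffusions}, arXiv:2501.01304.

\bibitem{Savare}
G.~Savar\'e,
\emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein
contraction of the heat flow in $\mathrm{RCD}(K,\infty)$ metric measure
spaces}, Discrete Contin. Dyn. Syst. \textbf{34} (2014).

\bibitem{Xu}
J.~Xu,
\emph{A remark on the rank of finite $p$-groups of birational
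automorphisms}, arXiv:1912.10865.

\end{thebibliography}

\end{document}
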